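\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sz}[1]{\langle #1\rangle}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\aff}{aff}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On the Voronoi conjecture for parallelohedra in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dutour Sikiri\'c, Garber and Magazinov proved the Voronoi conjecture for combinatorially Voronoi parallelohedra in dimension five, and Garber later proved it for all five-dimensional parallelohedra. We prove the conjecture for all six-dimensional parallelohedra.

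The proof needs neither a classification of parallelohedra nor a computer. We glue canonical scalings of dual cells, one dimension at a time. The obstruction to gluing is carried by the cells that are direct products, and we remove it by studying their parity classes.
\end{abstract}

\maketitle

\section{Introduction}

A {\it parallelohedron} is a convex $d$-dimensional polytope $P$ whose translates tile $\RR^d$. By the theorems of Minkowski~\cite{Min}, Venkov~\cite{Ven54} and McMullen~\cite{McM}, such a polytope is centrally symmetric and has a face-to-face tiling. We place the center of $P$ at the origin. The tiles are then $P_a=P+a$, where $a$ runs over a lattice $\Lambda$.

We say that $P$ is {\it affinely Voronoi} if it is the Dirichlet--Voronoi polytope of $\Lambda$ for some Euclidean metric. The following conjecture goes back to Voronoi~\cite{Vor}.

\begin{conjecture}
All parallelohedra are affinely Voronoi.
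\end{conjecture}

In arbitrary dimension it is known for zonotopes~\cite{Erd} and under restrictions on the faces of the tiling~\cite{Vor,Zhi,Ord,GGM}. Delaunay~\cite{Del} proved it for $d\le4$. For $d=5$, Dutour Sikiri\'c, Garber and Magazinov~\cite{DGM} proved it for {\it combinatorially Voronoi} parallelohedra, whose tilings have the combinatorics of a Dirichlet--Voronoi tiling. Their proof is a computer check of the $110\,244$ types found in~\cite{DGSW}. Garber~\cite{Gar} then settled the case $d=5$ in full. To our knowledge, for $d=6$ even the combinatorially Voronoi case was open. Our main result is the following.

\begin{theorem}\label{thm:main}
Every $6$-dimensional parallelohedron is affinely Voronoi.
\end{theorem}

Recall that $P$ has a {\it free direction} if $P+I$ is a parallelohedron for some segment $I$.

\begin{corollary}\label{cor:seven}
Every $7$-dimensional parallelohedron with a free direction is affinely Voronoi.
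\end{corollary}

We use Garber's theorem for $d=5$ and several earlier ideas. Gluing local scalings is Voronoi's method, developed in~\cite{RR,Ord,GGM}. The obstruction we study extends Ordine's incoherent parallelograms~\cite{Ord} to cells of higher dimension. Finding free directions by means of parity classes is an idea from~\cite{Gar}.

The sections are arranged as follows.

Section~\ref{sec:cells} collects the properties of dual cells.

Section~\ref{sec:free} recalls canonical scalings and disposes of parallelohedra with a free direction.

Section~\ref{sec:glue} defines the obstruction to gluing and gives two sufficient conditions for a scaling to exist.

Sections~\ref{sec:45} and~\ref{sec:6} construct scalings of the dual cells of dimensions $4$, $5$ and $6$.

Section~\ref{sec:main} completes the proof, and Section~\ref{sec:end} states what remains open.

\section{Dual cells of a parallelohedron}\label{sec:cells}

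\begin{definition}
If $G$ is a face of the tiling of codimension $k$, then $D(G)=\{a\in\Lambda: G\subset P_a\}$ is a {\it dual $k$-cell}, or simply a {\it cell} of dimension $k$.
\end{definition}

The cells form a regular cell decomposition of $\RR^d$ dual to the tiling. A non-empty intersection of cells is a cell. A $2$-cell is a triangle or a parallelogram. A $3$-cell is a tetrahedron, an octahedron, a quadrangular pyramid, a triangular prism or a cube~\cite{Del}. These names will always refer to cells. The letters $\Delta$ and $T$ denote triangles and tetrahedra unless stated otherwise.

The $1$-cells $\{a,a+t\}$ are called {\it edges}. Here $t$ is a {\it facet vector} and $\pm t$ is the {\it direction} of the edge. Its {\it normal} $n_t$ is the linear function equal to $\frac12$ on the facet $P\cap P_t$. The normals of the edges of a $k$-cell $D=D(G)$ span the $k$-dimensional annihilator $N(D)$ of $\lin G$. For $a\in D$ let $\sigma_a$ be the cone given by the inequalities $n_t\le0$ for the edges $\{a,a+t\}\subset D$. These cones are the tangent cones of the tiles along $G$. They form a complete fan of pointed cones in $\RR^d/\lin G$.

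We write $\equiv$ for congruence modulo $2\Lambda$ and call the elements of $\Lambda/2\Lambda$ {\it classes}. The next two facts are standard (cf.~\cite{Ord,Gar}) and will often be used without mention.

\begin{itemize}
\item[(D1)] The points of a cell lie in distinct classes. If $a,b$ lie in a common cell, then the smallest such cell is $[a,b]=D(P_a\cap P_b)$, and it is symmetric about $\frac{a+b}2$. If $a',b'$ also lie in a common cell and $a+b=a'+b'+2\tau$ with $\tau\in\Lambda$, then $[a,b]=[a',b']+\tau$.
\item[(D2)] If $\{a,a+t\}$ is an edge of $D$, then $0\le n_t(c-a)\le1$ for all $c\in D$. The value is $0$ exactly when $c+t\in D$, and $1$ exactly when $c-t\in D$.
\end{itemize}
For (D1), note that $\frac{a+b}2$ is the center of the face $P_a\cap P_b$. For (D2), take a relative interior point $v$ of $G$ and note that $v-a\in P\cap P_t$ and $v-c\in P$.

Let $A,B$ be subcells of $D$ with a common point, taken as the origin. If the sums $a+b$ are distinct and lie in $D$, we denote their set by $A\times B$. \emph{Such a product need not be a cell.} By (D2), the functions in $N(A)$ are constant on $B$. A product of edges is a {\it box}. We put
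\[
B_A=\{c\in D: c+A\subset D\},\qquad B_t=B_{\{0,t\}} .
\]
These sets are cells, being intersections of translates of $D$. By (D2), a point of $D$ belongs to $A\times B_A$ if and only if the functions in $N(A)$ take the same values at it as at some point of $A$. We abbreviate $\{0,t\}\times B$ to $t\times B$.

\begin{lemma}\label{lem:prod}
Let $d\le6$ and let $D$ be a cell.
\begin{enumerate}
\item If $A\times B\subset D$, then $N(A)\cap N(B)=0$.
\item Suppose that the directions of $D$ are divided into two kinds and no triangle of $D$ has edges of both kinds. Then $D=A\times B$, where $A$ and $B$ carry the two kinds. The subcells of $D$ are the products of subcells of $A$ and $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Assertion (1).} First let $A=D(G)$ have dimension at most $3$. We claim that its image in $\RR^d/\lin G$ is full-dimensional. A hyperplane separating $P_a$ from $P_b$ gives a non-constant function in $N(A)$ whose extreme values on $A$ are attained at $a$ and $b$. So the image is an antipodal set of $|A|$ points. Such a set has at most two points on a line and at most four in a plane, and four only if they are the vertices of a parallelogram~\cite{DG}. By (D2) a tetrahedron cannot have this image. The claim follows, and it implies (1), since $N(B)$ is constant on $A$.

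If both $A$ and $B$ had dimension at least $4$, this argument applied to a $3$-cell of $A$ would give $d\ge7$.

{\bf Assertion (2).} Let $0\in D$. Write $p=x(p)+y(p)$, where $x(p)$ and $y(p)$ are the sums of the steps of the two kinds along a path from $0$ to $p$. They do not depend on the path, because the $2$-skeleton of $D$ is simply connected.

We show by induction on $\dim[b,c]$ that $[b,c]$ has a point with coordinates $(x(b),y(c))$. Let $b'$ be a neighbor of $b$ in $[b,c]$, so that $[b',c]$ is a smaller cell. If $x(b')=x(b)$, we are done. Otherwise $y(b')=y(b)$, so there is a point with coordinates $(x(c),y(b))$, and we reflect it in $\frac{b+c}2$.

Thus $D=A\times B$ with $A=x(D)$ and $B=y(D)$. The set $A$ is a cell, being the intersection of the cells $B_t$ over the edges $\{0,t\}\subset B$. So is $B$. By (1), the fan of $D$ is the product of the fans of $A$ and $B$.
\end{proof}

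Two directions are {\it linked} in $D$ if they are joined by a chain of triangles of $D$ in which consecutive triangles share a direction. By Lemma~\ref{lem:prod}, $D$ is a product of {\it factors}, one for each class of linked directions.

For $X\subset\Lambda$ let $X^{(2)}$ and $X^{(3)}$ be the sets of classes of sums of two and of three points of $X$, with repetitions allowed. Let $\sz X$ be the subspace generated by $X^{(2)}$. The coset of $\sz X$ containing $X$ is the {\it span} of $X$. We call $X$ {\it complete} if $X^{(2)}=\sz X$. In that case $X^{(3)}$ is the span of $X$.

A cell $A$ of dimension at most $3$ has $\dim\sz A=\dim A$, and it is complete unless it is a tetrahedron. A product of complete cells is complete, and the dimensions of the spans add up. For a tetrahedron, $T^{(3)}$ is the span of $T$, and $T^{(2)}$ misses only the class $x_T$ of the sum of the four points.

If $H$ is a facet of a face $G$, we call the points of $D(H)\setminus D(G)$ {\it new on $H$}.

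\begin{lemma}\label{lem:new}
Let $D=D(G)$.
\begin{enumerate}
\item If a cell $D'$ contains $D$, then no point of $D'\setminus D$ lies in $D^{(3)}$.
\item If $g,g'$ are new on non-parallel facets $H,H'$ of $G$, then $g+g'\notin D^{(2)}$.
\item Let $g,g'$ be new on distinct parallel facets $H,H'$, and let $g+b=g'+b'+2\tau$ with $b,b'\in D$ and $\tau\in\Lambda$. Then $b'+\tau$ and $g'+\tau$ are opposite points of $[g,b]$, and $b'+\tau$ is new on $H$.
\item If in (3) also $b,b'\in B_t$, then two points new on $H$ differ by $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in D'\setminus D$, $b\in D$ and $\Phi=P_g\cap P_b$. The faces $\Phi$ and $G$ of $P_b$ intersect and $G\not\subset\Phi$, so $\lin G\not\subset\lin\Phi$. If (1) failed, then for a suitable $b$ a translate of $\Phi$ would contain $G$. If (2) failed, then $\Phi$ would contain $H$ and a translate of $H'$. Both are impossible.

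The first part of (3) is (D1). Put $c=b'+\tau$, and take an affine function which is non-positive on $P_c$ and vanishes on $P_c$ exactly along $\Phi$. It vanishes on $H'+\tau$ and is negative inside $G+\tau$. It also vanishes on $H$, so it is positive inside $G$. Hence $c\notin D$. For (4), apply (3) also to $b+t$ and $b'+t$, with the same $\tau$.
\end{proof}

\begin{lemma}\label{lem:star}
Let $D$ be a cell containing $0$.
\begin{enumerate}
\item Let $[0,a]\subset D$ be an edge or a parallelogram, and let $\{0,e\}$ be an edge of it. If $b,c\in D$ and $b+c\equiv a$, then $e\in[0,b]\cup[0,c]$.
\item If $D$ contains six distinct points $a_i$, $m-a_i$ $(i=1,2,3)$, then the set $\{a_1,a_2,m-a_1,m-a_2\}$ is not a cell.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the points $b,c$ are opposite in a translate of $[0,a]$. So one of them, say $b$, has $b-e\in D$, and then $[0,b]=[e,b-e]$. In (2), the cell $[a_1,m-a_1]$ contains $a_3$.
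\end{proof}

\section{Canonical scalings and free directions}\label{sec:free}

\begin{definition}
A {\it scaling} of a cell $D$ is a real function $s$ on its directions such that
\begin{equation}\label{eq:scal}
e^{s(t_1)}n_{t_1}+e^{s(t_2)}n_{t_2}+e^{s(t_3)}n_{t_3}=0
\end{equation}
for every triangle of $D$ with edge vectors $t_1+t_2+t_3=0$. If a scaling exists, $D$ is {\it scalable}. A scaling of $P$ is defined in the same way, using all triangles.
\end{definition}

Two scalings of a cell differ by a function constant on the classes of linked directions. A product of scalable cells is scalable. Every scaling has a {\it potential} $\phi:D\to N(D)$, which satisfies $\phi(a+t)-\phi(a)=e^{s(t)}n_t$ on the edges.

We use the following known results.

\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}
\item $P$ is affinely Voronoi if it has a scaling \cite{Vor,DeG}.
\item Cells of dimension at most $3$ are scalable \cite{Ord,GGM}; see also \cite[Sections 2 and 3]{DGM}.
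\item If the directions of the tiling are not all linked, then $P$ is a direct product of parallelohedra of smaller dimension \cite{OM}.
\item Let $I$ be a segment parallel to $u\ne0$. Then $P+I$ is a parallelohedron if and only if every triangle has an edge with $n_t(u)=0$ \cite{DGrM}. If $P+I$ is affinely Voronoi, so is $P$ (Grishukhin and V\'egh; see \cite[Section 2.3]{Gar}).
\item If a segment parallel to $u$ is a Minkowski summand of $P$, then the facet vectors with $n_t(u)=0$ generate a lattice $\Lambda_0$ in a hyperplane transversal to $u$. The projection of $P$ to this hyperplane along $u$ is a parallelohedron with the lattice $\Lambda_0$ \cite{Ven59}.
\item The Voronoi conjecture holds for $d\le5$ \cite{Del,Gar}.
\end{enumerate}
\end{proposition}

Parallelohedra with a free direction were studied in~\cite{Mag} and~\cite{Gar}, and we claim no novelty for the next two statements. We include short proofs of the forms that we need. The first statement is Magazinov's theorem on crosses~\cite{Mag}.

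\begin{lemma}\label{lem:cross}
Suppose that every facet vector of a Dirichlet--Voronoi polytope is orthogonal to one of two non-zero vectors $q,q'$. Then the polytope is an orthogonal product of two polytopes of smaller dimension.
\end{lemma}

\begin{proof}
Say that a facet vector is of the first kind if it is not orthogonal to $q$. These vectors span a subspace $V$ with $0\ne V\subset q'^\perp$. The facet vectors outside $V$ are of the second kind. It suffices to show that the two kinds are orthogonal.

If not, choose $s$ of the first kind and $t$ of the second with $s\cdot t<0$ and $|s|^2+|t|^2$ minimal. A non-zero lattice vector is a facet vector exactly when it is not a sum of two non-zero lattice vectors with non-negative inner product. Hence every lattice vector $p$ is a sum of facet vectors whose squared lengths add up to at most $|p|^2$. Write $s+t=\sum r_i$ with facet vectors $r_i$ and $\sum|r_i|^2$ minimal. Then $r_i\cdot r_j\ge0$ and $\sum|r_i|^2<|s|^2+|t|^2$.

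Let $a$ and $b$ be the sums of the $r_i$ of the first and of the second kind. They are non-zero, since $a\cdot q=s\cdot q$ and $b-t\in V$. Either all terms of $a$ are shorter than $s$, or all terms of $b$ are shorter than $t$. In the first case $a\cdot t=0$ by minimality, so $a\cdot s=a\cdot(s+t)\ge|a|^2$. As $s$ is a facet vector, this gives $a=s$, contrary to $s\cdot t<0$. The second case is symmetric.
\end{proof}

\begin{proposition}\label{prop:free}
If the Voronoi conjecture holds in dimension $d-1$, then it holds for all $d$-dimensional parallelohedra with a free direction.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:known}(4) we may replace $P$ by $P+I$. We call the direction $u$ of $I$ vertical. Choose a metric in which the projection $P_0$ is the Dirichlet--Voronoi polytope of $\Lambda_0$, and let $W=\partial P_0+\Lambda_0$. The convex function
\[
f_q(x)=\max_{\lambda\in\Lambda_0}\bigl((x-q)\cdot\lambda-\tfrac12|\lambda|^2\bigr)
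\]
has its creases on $W+q$, where its gradient jumps by facet vectors.

The tiles in one coset of $\Lambda_0$ meet every vertical line in a segment of positive length, which varies continuously. So the cosets are linearly ordered. The boundary between $P+\Lambda_0$ and the next coset is the graph of a continuous function $g$. For some $p$, this function is linear on the regions cut out by $W\cup(W+p)$. Over a $(d-2)$-dimensional piece common to $W$ and $W+p$ lies a parallelogram, and $g$ has no crease. Over any other piece lies a triangle, and the jump of $\nabla g$ is a positive multiple of the jump of $\nabla(f_0-f_p)$. Call this multiple the {\it ratio} of the piece.

It suffices to prove that the ratio has a single value $\mu_i$ on the pieces belonging to the $i$-th irreducible orthogonal factor of $P_0$. Indeed, we then normalize the normals of non-vertical facets to take the values $\pm1$ at $u$, and give a facet vector $z$ of the $i$-th factor the normal $\mu_iz$. This is a scaling of $P$.

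Fix $\mu$. There is a piecewise linear function $g_\mu$ which has the creases of $f_0-f_p$ on the pieces of ratio $\mu$ and no other creases. To see this, we check that the prescribed jumps add up to zero around each face of codimension $3$ on the graph. Its cell is scalable and consists of two cells, one in each coset. If one of them is a triangle, then all edges of both are parallel to its edges, so all ratios at this face are equal. Otherwise every crease continues straight through the face with the same ratio. In both cases the sum is zero.

We may assume that $\nabla g_\mu$ takes values in $\Lambda_0$. The reflection $x\mapsto p-x$ preserves the ratios and changes the sign of the periodic distribution $\nabla^2g_\mu$. So the mean of this distribution is zero, and $g_\mu(x+\lambda)=g_\mu(x)+q\cdot\lambda$ for some $q$. The function $f=f_0-g_\mu$ is convex, has its gradients in $\Lambda_0$, and satisfies $f(x+\lambda)=f(x)+(x-q)\cdot\lambda+\frac12|\lambda|^2$. Hence $f=f_q+\mathrm{const}$. Likewise $f_p+g_\mu=f_{q'}+\mathrm{const}$, where $q'=p-q$. Adding, we get $W\subset(W+q)\cup(W+q')$.

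Let $z$ be a facet vector of $P_0$. The center $z/2$ of its facet lies in a parallel facet of $W+q$, say. Then some $\tilde q\in q+\Lambda_0$ satisfies $\tilde q\perp z$ and $\tilde q\pm z/2\in P_0$. If $\tilde q-\lambda$ is another representative in $P_0$, then $\tilde q$ lies on the bisector of $\lambda$, which forces $\lambda\perp z$. So, after we move $q$ and $q'$ into $P_0$, every facet vector is orthogonal to $q$ or to $q'$.

By Lemma~\ref{lem:cross}, in each irreducible factor the component of $q$ or of $q'$ vanishes. In the first case no piece of this factor has ratio $\mu$. In the second case all of them do.
\end{proof}

From now on $d=6$. Propositions~\ref{prop:known} and~\ref{prop:free} allow us to make two assumptions.
\begin{itemize}
\item[(A)] All directions of the tiling are linked.
\item[(B)] For every hyperplane $S\subset\Lambda/2\Lambda$, the normals of the facet vectors with classes in $S$ span a $6$-dimensional space.
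\end{itemize}
Indeed, every triangle has an edge vector in $S$, so a failure of (B) gives a free direction. We mostly use (B) in the following form.
\begin{itemize}
\item[(B$'$)] If $X$ is a $5$-cell, or a product of cells of total dimension $5$ contained in a cell, then $X^{(2)}$ contains no hyperplane.
\end{itemize}
This follows because a facet vector with class in $X^{(2)}$ is an edge vector of $X$. In particular, no $4$-cell is a box, since a $5$-cell containing it would violate (B$'$).

\section{Gluing approach}\label{sec:glue}

Let $\mathcal K$ be either the complex of proper subcells of a $k$-cell $D$, where $k\ge4$, or the complex of all cells. It is a sphere of dimension $m=k-1$ or a Euclidean space of dimension $m=6$. We call its $m$-cells {\it chambers} and its $(m-1)$-cells {\it walls}. Let $\Gamma$ be the group generated by the reflections $x\mapsto\lambda-x$, $\lambda\in\Lambda$, that preserve $\mathcal K$.

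Fix an orientation of $\mathcal K$. An antisymmetric function of two adjacent chambers is then an $(m-1)$-chain, and its sums around $(m-2)$-cells are the coefficients of its boundary. Every such cycle is the jump of a function on chambers.

Assume that all chambers are scalable. Choose scalings $s_C$, equal for chambers in the same $\Gamma$-orbit. For the wall $E$ between $C$ and $C'$, let $\kappa(E)$ be the restriction of $s_C-s_{C'}$ to the directions of $E$. It is constant on each factor of $E$, and
\begin{equation}\label{eq:cyc}
\sum_{E\supset F}\pm\kappa(E)(t)=0\quad\text{for every $(m-2)$-cell $F$ and every direction $t$ of $F$.}
\end{equation}

If $E$ has two factors of dimension at least $2$, then by (B$'$) it has no other factors. We denote the difference of the two values of $\kappa(E)$ by $w(E)$. For any other wall, let $\kappa_0(E)$ be the value of $\kappa(E)$ on the factor of dimension at least $2$, or on a chosen factor if $E$ is a box. If $E=e\times F$, put $c_e(E)=\kappa(E)(e)-\kappa_0(E)$, and otherwise put $c_e(E)=0$. Finally, let
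\[
Z_e=\sum_F c_e(e\times F)\,F,\qquad \gamma_e=\partial Z_e .
\]
In the case of a cell $D$ these are chains in $B_e$. The coefficient of $F'$ in $\gamma_e$ is, up to sign, the sum of $c_e$ around $e\times F'$. It is zero if $e\times F'$ is not a cell.

\begin{lemma}\label{lem:glue}
If $w=0$ and $\gamma_e=0$ for all $e$, then $D$ (respectively, $P$) has a scaling.
\end{lemma}

\begin{proof}
On every wall, $\kappa$ is a constant plus the terms $c_e$. After averaging we may assume that each $c_e$ is $\Gamma$-invariant. We remove these terms one direction $e$ at a time. Put the origin at an end of an edge of direction $e$. Let $H=\{\lambda\in\Lambda:n_e(\lambda)\in\ZZ\}$, and call the points outside $H$ {\it inner}.

{\bf The case of a cell.} The cycle $Z_e$ bounds a chain $Y$ in $B_e$. Closing $e\times Z_e$ with $Y$ and $Y+e$ gives a cycle, which is the jump of a function $\chi$ on chambers. Average $\chi$ over $\Gamma$. Its jump is still $c_e$ on the walls with direction $e$, and zero on the walls containing an inner point. By (D1), two inner points lie in a common chamber or are exchanged by $\Gamma$. So $\chi$ has one value on all chambers containing inner points.

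{\bf The case of the whole complex.} The sum of $c_e(E)E$ over the walls $E\subset H$ is a cycle, since $\gamma_e=0$ and the sum is invariant under translation by $e$. Let it be the jump of $\chi$. The maps $x\mapsto\pm x+\lambda$, $\lambda\in H$, change $\chi$ by constants. They form a group generated by involutions, so they preserve $\chi$.

For an inner point $p$, the function $\chi$ has a single value $\chi(p)$ on the chambers containing $p$, and adjacent inner points have equal values. Let $t,t'\notin H$ be facet vectors. If $t+t'\notin H$, then $\chi(t)=\chi(t+t')=\chi(t')$. Otherwise $\chi(t')=\chi(-t)=\chi(t)$. Every inner point is joined through inner points to a neighbor of $H$. So again $\chi$ has one value on all chambers containing inner points.

In both cases we normalize this value to be zero. A chamber that lies in $H$ and has direction $e$ is of the form $e\times C'$ by (D2). Subtract $\chi(C)$ from $s_C(e)$ for each such chamber $C$, and extend this change by $\Gamma$. This removes $c_e$ and changes nothing else.

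Now $\kappa$ is constant on each wall. By~\eqref{eq:cyc} it is the jump of a function on chambers, which is $\Gamma$-invariant because $\Gamma$ is generated by involutions. After we subtract this function, the scalings agree across all walls and define a $\Gamma$-invariant function on edges. This function depends only on the direction. For the whole complex that is clear. Two parallel edges $\{a,a+t\}$ and $\{b,b+t\}$ of $D$ lie in $[a,b+t]$, so they lie in a common chamber or are exchanged by $\Gamma$.
\end{proof}

Our second condition concerns a $k$-cell $D$ containing a product $A=A_1\times A_2$ of cells of positive dimensions adding up to $k-1$. Call an edge {\it horizontal} if it is parallel to an edge of $A$. The components of the graph of horizontal edges are the {\it layers} of $D$. By (D2), $A$ is a layer.

\begin{lemma}\label{lem:layers}
In this situation, let $k\ge4$ and let all proper subcells of $D$ be scalable. If $D$ has two layers, or if $k=4$, then $D$ is scalable.
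\end{lemma}

\begin{proof}
In the space of the fan, the common kernel of $N(A_1)\oplus N(A_2)$ is a line $\RR u$, which we call vertical. Let $x=(x_1,x_2)$ be the coordinates given by $N(A_1)$ and $N(A_2)$. For a layer $L$ let $U_L$ be the union of its cones.

{\bf A construction.} Suppose that the cones of $A$, and those of $L$, project onto products of complete fans in $x_1$ and $x_2$. Suppose also that $U_A$ and $U_L$ meet along the graph of a continuous function $g(x)$. Then $g$ is linear on products of cones, so $g=g_1(x_1)+g_2(x_2)$.

Scale the edges between $A$ and $L$ so that $e^{s(t)}|n_t(u)|=1$. A triangle meeting both $A$ and $L$ corresponds to a crease of $g_1$ or $g_2$. For it,~\eqref{eq:scal} says that the scaled normal of the third edge is the jump of the gradient at that crease.

Fix a generic $x_2$, and consider the point of the graph over $(0,x_2)$. Its cell $F$ is a proper subcell of $D$. It has a triangle for every crease of $g_1$, and a translate of every triangle of $A$ or $L$ with normals in $N(A_1)$. For a potential $\phi$ on $F$, the value $\phi(u)$ is constant on $F\cap A$ and on $F\cap L$. So some scaling of $F$ has the chosen values on the edges between $A$ and $L$. Use it for the directions with normals in $N(A_1)$, and do the same for $A_2$. Then~\eqref{eq:scal} holds for all triangles in $A\cup L$.

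{\bf Two layers.} Let $D=A\cup L$. If one cone of a layer contains $u$, then all of them do, and likewise for $-u$. The cones are pointed, so we may assume that $u$ lies exactly in the cones of $A$ and $-u$ exactly in those of $L$. Thus $A$ and $L$ are proper cells, and their cones project onto their fans. Moreover, $U_A$ and $U_L$ meet along a graph.

By (D2), horizontal steps from different factors commute. So $L=L_1+L_2$, where $L_i$ is connected by edges parallel to those of $A_i$. By (D1), each edge of $L$ lies in a translate of some $L_i$. A potential on $L$ shows that its normal lies in $N(A_i)$. Hence the fan of $L$ is a product, and the construction gives a scaling of $D$.

{\bf The case $k=4$.} Now $A$ is the product of an edge and a $2$-cell. Let $0\in A$, let $\Lambda_A$ be the lattice generated by $A$, and let $v$ be a relative interior point of the face dual to $D$. The projection $Q$ of $P$ to the $x$-space is a hexagonal prism or a parallelepiped. Indeed, it lies in the polytope given by $|n_t|\le\frac12$ for horizontal $t$, and the vertices of that polytope are the images of $\pm(v-A)\subset P$.

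So the tiles of each coset of $\Lambda_A$ project onto a face-to-face tiling by $Q$. By (D2), the layers are the intersections of $D$ with these cosets, and the cones of each layer project onto a complete product fan. For $x$ outside a set of codimension $2$, each $U_L$ meets the vertical line over $x$ in an interval of positive length, which varies continuously. Hence the layers are linearly ordered, and non-horizontal edges join consecutive layers.

Let $L,L',L''$ be consecutive, $c\in L$ and $c'\in L''$. The symmetry of $[c,c']$ exchanges $L$ and $L''$, so it preserves $L'$. Thus $c+c'$ is a sum of two points of $L'$. This excludes $L=A$, since no point of $D\setminus A$ lies in the span of $A$, by (D1) and Lemma~\ref{lem:new}(1) applied to the triangles of $A$. It remains to treat three layers $L,A,L''$. The construction applies on each side. We must check that the two results agree on each edge or triangle factor $A_0$ of $A$.

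Write $c+c'=a+a'$ with $a,a'\in A$, and let $\pi$ be the projection given by $N(A_0)$. If $\pi(c)$ or $\pi(c')$ lies in $\pi(\Lambda_A)$, then all of $\pi(D)$ does. Then $D=A_0\times B_{A_0}$ is scalable, so we exclude this case. Now $\pi(a)\ne\pi(a')$ for all such $c,c',a,a'$, because $\pi(v-a)$ is a vertex of $\pi(P)$. So $F=[c,c']$ contains an edge with a direction $z$ of $A_0$.

This edge is not a factor of $F$, since otherwise we could replace $c'$ by $c'\pm z$ and get $\pi(a)=\pi(a')$. So $z$ occurs in a triangle of $F$. If the triangle were horizontal, then it and its mirror image in $F$ would be translates of $A_0$ and $-A_0$. They would lie in the two outer layers, which gives the excluded case. So the triangle joins $A$ to one outer layer, and its mirror image joins $A$ to the other. The two prescribe the same value of $s(z)$, as required.
\end{proof}

\section{Dual cells of dimensions four and five}\label{sec:45}

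\begin{proposition}\label{prop:4}
Every $4$-cell $D$ is scalable.
\end{proposition}

\begin{proof}
If some $B_t$ has three points or more, then it contains a $2$-cell and Lemma~\ref{lem:layers} applies. So let $|B_t|\le2$ for all $t$. Then a parallelogram contains all edges of $D$ in its two directions, and two parallelograms share at most one point. Following~\cite{Ord}, call a parallelogram {\it incoherent} if $\kappa$ is not constant on it. By Lemma~\ref{lem:glue} it suffices to show that there are none.

As in~\cite{Ord}, each point $a$ of an incoherent parallelogram $\Pi$ lies in another one. Suppose not, and let $t,t'$ be the edges of $\Pi$ at $a$. Give $\Pi$ the coefficient $\kappa(\Pi)(t)$, and give every other wall through $a$ its constant value of $\kappa$. By~\eqref{eq:cyc}, the boundary of this chain has a non-zero coefficient at exactly one edge through $a$, namely $t'$. This contradicts $\partial\partial=0$.

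So let $\Pi,\Pi'$ be incoherent and contain $0$. Then $S=\sz\Pi\oplus\sz{\Pi'}$ has dimension $4$ and lies in $D^{(2)}$. We have $D\cap S=\Pi\cup\Pi'$. Indeed, if $p\equiv a+b$ with $a\in\Pi\setminus0$ and $b\in\Pi'\setminus0$, then $[b,p]$ is a translate of $[0,a]$, so a direction of $\Pi$ occurs outside $\Pi$.

Let $G$ be the polygon dual to $D$. By Lemma~\ref{lem:new}, the new points on its sides avoid the cosets of $S$ that meet $D$, and non-parallel sides use different cosets. Therefore $L=D\setminus S$ lies in a single coset.

Each $a\in\Pi\setminus0$ lies in a second parallelogram. It consists of $a$, a point $b\in\Pi'\setminus0$, and two points of $L$ whose sum is congruent to $a+b$. The same holds for each $b\in\Pi'\setminus0$. View the coset of $L$ as a $4\times4$ table $\sz\Pi\times\sz{\Pi'}$. Then $L$ meets at least three rows and three columns, so $L+(\Pi\cup\Pi')$ misses at most one class of the table.

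It follows that $G$ has two pairs of parallel sides, one for each remaining coset. By Lemma~\ref{lem:new}(2), the sum of new points on adjacent sides is always the missing class. So all new points on a pair of opposite sides are congruent. This contradicts Lemma~\ref{lem:new}(4), applied with $b=b'$.
\end{proof}

\begin{proposition}\label{prop:5}
Every $5$-cell $D$ is scalable.
\end{proposition}

\begin{proof}
By (B$'$) and Lemma~\ref{lem:new}(1),
\begin{equation}\label{eq:small}
D^{(2)}\text{ contains no hyperplane, and }D^{(3)}\ne\Lambda/2\Lambda .
\end{equation}
The walls with several factors are prisms and cubes. For a parallelogram $e\times z$, relation~\eqref{eq:cyc} shows that the coefficient of its edge $z$ in $\gamma_e$ equals, up to sign, that of its edge $e$ in $\gamma_z$. Call the parallelogram {\it marked} if this coefficient is not zero. If nothing is marked, Lemma~\ref{lem:glue} applies.

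\smallskip
{\bf Case 1: $D$ contains a box $C=e_1\times e_2\times e_3$.} Let $0\in C$. Every coset of $\sz C$ that meets $D$ lies in $D^{(2)}$, and the sum of two such cosets lies in $D^{(3)}$.

If some of the directions $e_i$ occur in one coset, then $D$ has a box with these directions in that coset. Indeed, edges of directions $e_1$ and $e_2$ in one coset have ends that coincide or differ by $\pm e_3$, and (D2) applies. An edge of direction $e_3$ in this coset then meets the resulting box.

We claim that some $e_i$ occurs only in $C$. Otherwise take a smallest family of non-zero cosets in which all three occur.
\begin{itemize}
\item If it is one coset, then $D$ fills a $4$-dimensional subspace. As $\dim N(D)=5$, it has a further point, so $D^{(2)}$ contains a hyperplane.
\item If it is two cosets, or three with zero sum, then again $D^{(2)}$ contains a hyperplane.
\item If it is three independent cosets, then $D^{(3)}$ is everything.
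\end{itemize}
So we may assume that $e_3$ occurs only in $C$.

Every parallelogram has one of the directions $e_i$. This follows from (D1) if two of its points lie in one coset. Otherwise it meets four cosets forming an affine plane, contrary to~\eqref{eq:small}. Hence the prisms are $e_1\times\Delta$ or $e_2\times\Delta$, and the cubes have factors $e_1$ and $e_2$. On a cube choose $\kappa_0$ to be the value on the third factor. Then $\gamma_z=0$ for $z\ne e_1,e_2$. So the cycle $\gamma_{e_1}$ consists of edges of direction $e_2$. These are disjoint, so nothing is marked.

\smallskip
{\bf Case 2: $D$ contains no such box.} Let a marked parallelogram contain $0$. Join two edges at $0$ if they span a marked parallelogram. Since each $\gamma_e$ is a cycle, the resulting graph contains a circuit. A circuit of length $3$ gives a box. A circuit of length at least $6$ gives three parallelograms with six distinct edges at $0$. These edges are independent modulo $2$ by Lemma~\ref{lem:star}(1), so $D^{(3)}$ is everything. Thus the length is $4$ or $5$.

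Suppose that the circuit is $e_1,\dots,e_5$, and let $X=\{0,e_i,e_i+e_{i+1}\}$, with indices modulo $5$. The $e_i$ are independent by Lemma~\ref{lem:star}(1). The set $X^{(2)}$ misses only the class $\xi=\sum e_i$ of the hyperplane $\sz X$. By~\eqref{eq:small}, $D$ has at most one point outside $\sz X$, and none in $\xi+X$. Any other point $p\in D\setminus X$ satisfies $p\equiv e_i+b$, where $b=e_{i+2}$ or $b=e_{i+2}+e_{i+3}$. Then $p=b\pm e_i$, and the minus sign is impossible since $e_i\notin[0,b]$. So $n_{e_i}(e_{i+2})=0$, and $e_i,e_{i+1},e_{i+2}$ span a box. Thus $|D\setminus X|\le1$. Now $B_{e_1}=\{0,e_2,e_5\}$, so $\gamma_{e_1}$ contains the edge $t=e_2-e_5$, and $\gamma_t\ne0$. But $B_t$ has only two points, a contradiction.

So the circuit is $z,e,z',e'$. Put $\Delta=\{0,z,z'\}$, $\Delta'=\{0,e,e'\}$ and $E=\Delta+\Delta'\subset D$. We do not yet know that these sets are cells. The cell $[z,z']\subset B_e$ is an edge, since otherwise it would have two parallel edges and give a box with $e$. Likewise $[e,e']$ is an edge. The space $S=E^{(2)}$ has dimension $4$. In a coset of $S$, we call the cosets of $\sz\Delta$ {\it rows} and those of $\sz{\Delta'}$ {\it columns}.

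We have $D\cap S=E$. For example, let $p\equiv z+z'+b+b'$ with $b,b'\in\Delta'$. Then $[p,z'+b]$ is a translate of $[0,z+b']$, so $z'+b$ lies on an edge of direction $z$. But $0<n_z(z')<1$.

Directions of $\Delta$ and of $\Delta'$ cannot both occur outside $E$. If two such edges lie in different cosets of $S$, then $D^{(3)}$ is everything. If they lie in one coset, then two of their ends are opposite in a translate of a box $[0,a+b]$ with $a\in\Delta$, $b\in\Delta'$. By (D2) that coset then contains the product of the two edges, so it lies in $D^{(2)}$. Both conclusions contradict~\eqref{eq:small}.

Assume therefore that the directions of $\Delta'$ occur only in $E$. Then $\Delta=B_e$ is a triangle. Each edge of $\Delta'$ spans marked parallelograms with all three edges of $\Delta$ or with none.

{\it Suppose that the directions of $\Delta$ also occur only in $E$.} Then all nine parallelograms of $E$ are marked, so all six prisms of $E$ are cells. They form a cycle in $\mathcal K$, which is the jump of a non-constant function $\chi$. The cell $D$ is not centrally symmetric, because $E$ is not. So any two points lie in a common chamber, and $\chi$ is constant on the chambers not contained in $E$. Hence some chamber lies in $E$, and by Lemma~\ref{lem:prod} it equals $E$. Adding a constant to $s_E$ on the directions of $\Delta'$ removes the marks on $E$. There are no other parallelograms: $D$ meets at most three cosets of $S$, so each parallelogram has two points in one coset and hence a direction of $E$. Lemma~\ref{lem:glue} applies.

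{\it Suppose that a direction of $\Delta$ occurs in a part $L$ of $D$ lying in a non-zero coset.} Then $L+E$ covers three full rows. If $D$ met a third coset, then $D^{(3)}$ would miss at most one row. This row would contain the new points at both ends of the segment dual to $D$, contrary to Lemma~\ref{lem:new}(4) with $t=e$. So $D=E\cup L$.

Let $L_1$ be the part of $L$ in the row of our edge. It is an edge or a translate of $\pm\Delta$. By~\eqref{eq:small}, the other rows of $L$ contain no edges. So for each edge $t$ of $\Delta$, the cell $B_t$ consists of a copy of $\Delta'$ and at most one more point. In particular $\Delta'$ is a triangle. If $L=L_1$, Lemma~\ref{lem:layers} finishes the proof.

Let $p\in L\setminus L_1$. For $h\in L_1$, the cell $[p,h]$ is a translate of a cell $[a,b]$ with $a,b\in E$ in different rows. This cell is not contained in $E$, since $L$ has no direction of $\Delta'$. Hence $p+h\equiv t+e+e'$ for an edge $t$ of $\Delta$, and no parallelogram with direction $e-e'$ is marked. So each of the three cycles $\gamma_t$ joins both $e$ and $e'$ to the extra point of $B_t$. By Lemma~\ref{lem:star}(2) we get $L_1=\Delta+h$ for some $h$, and then $p\equiv h+z+z'+e+e'$. Now $[p,e]$ is a translate of the marked parallelogram $[h+z,z'+e']$. So $e$ lies on an edge of direction $z-z'$, contrary to (D2).
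\end{proof}

\section{Dual cells of dimension six}\label{sec:6}

We first restrict the products that have a triangle as a factor.

\begin{lemma}\label{lem:tri}
For a triangle $\Delta$ in any cell, $B_\Delta$ has dimension at most $2$ or is a tetrahedron.
\end{lemma}

\begin{proof}
By (B$'$), every $3$-cell of $B_\Delta$ is a tetrahedron. Suppose that $B_\Delta$ contains $X=T\cup\{r\}$ with $r\notin T$. Then $\dim\sz X=4$ by Lemma~\ref{lem:new}(1). The non-zero classes of $\sz X$ are the sums of two or four distinct points. None lies in $\sz\Delta$: a relation $b_1+b_2\equiv b_3+b_4+z$ with $b_1,b_2\in T$ would equate the classes of an edge and a non-edge. So the lattice $H$ generated by the differences of points of $\Delta+X$ maps onto $\Lambda/2\Lambda$.

By (D1), a facet vector outside $H$ is congruent modulo $\sz\Delta$ to one of the five sums of four points. No three such sums add up to zero. So every $2$-cell has an even number of edge vectors outside $H$. The indicator function of the facet vectors outside $H$ therefore extends to a homomorphism $\Lambda\to\ZZ/2\ZZ$. We may include all of $B_\Delta$ among the generators of $H$ without affecting this argument. Then $H$ is generated by facet vectors, so the homomorphism vanishes on $H$ and hence everywhere. Thus $H=\Lambda$.

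Project along the face dual to $\Delta$. The image of $P$ is a hexagon, and the image of $\Lambda=H$ is the lattice of this hexagon. If a facet vector $t$ has non-zero image, then $t/2$ projects to the boundary of the hexagon, so $t$ is a direction of $\Delta$. Hence the directions of $\Delta$ are linked to no others, contrary to (A).
\end{proof}

Let $E=\Delta\times\Delta'$ be a cell, dual to a polygon $G$. We use rows and columns in the cosets of $\sz E$ as before. If $D\supset E$, then two points of $D$ in one coset are opposite in a translate of a box of $E$. So the {\it part} of $D$ in a coset is a product $M_1\times M_2$. Here $M_1$ is a point, an edge or a translate of $\pm\Delta$, and similarly for $M_2$ and $\Delta'$. By Lemma~\ref{lem:new}, the new points on the sides of $G$ lie in the three cosets not containing $E$, and sides that use the same coset are parallel.

\begin{lemma}\label{lem:side}
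Let $E=\Delta\times\Delta'$ be a cell, let $T=\Delta'\cup\{r\}$, and let $A=\Delta\times T$ be contained in a cell $D$.
\begin{enumerate}
\item Every point of $D$ in the span of $A$ belongs to $A$.
\item If a side $H$ of $G$ has a new point $g$ in the coset of $r$, then $D(H)=A$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Assertion (1).} The part of $D$ in the coset of $E$ is $E$. The part in the coset of $r$ is connected by edges parallel to those of $E$, so it lies in $\Delta\times B_\Delta$. This product is $A$ by Lemma~\ref{lem:tri}.

{\bf Assertion (2).} The set $g+E$ meets three rows, and $A^{(2)}$ contains three rows of the same coset. So some $[g,a]$ with $a\in E$ is a translate of some $[p,q]$ with $p\in\Delta+r$, $q\in E$. If $[p,q]$ had a point outside $A$, then by (1) and its symmetry it would meet all four cosets. Then $D(H)^{(3)}$ would be everything, which is impossible. So $[p,q]$ is a box in $A$.

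It follows that $g$ lies in a product $\Delta\times T^*\subset D(H)$, where $T^*=\Delta'\cup\{r^*\}$ has an edge at $r^*$ parallel to an edge of $T$ at $r$. In particular $N(T^*)=N(T)$ and $\sz{T^*}=\sz T$. If $r^*\not\equiv r$, then $T^{(2)}\cup T^{*(2)}=\sz T$, and the hyperplane $\sz A$ violates (B). So $r^*\equiv r$. Then $r^*-b=\pm(r-b)$ for all three $b\in\Delta'$, which gives $r^*=r$.

Thus $A\subset D(H)$. If $D(H)$ had another point, then by (1) the set $D(H)^{(3)}$ would miss at most one row. This contradicts Lemma~\ref{lem:new}(4) for the segment $H$ and an edge $t$ of $\Delta'$.
\end{proof}

\begin{proposition}\label{prop:6}
Every $6$-cell $D$ is scalable.
\end{proposition}

\begin{proof}
Suppose that $D$ is not scalable, and let $v$ be its dual vertex. For a triangle $\Delta$ consider the $2$-chain
\[
Y_\Delta=\sum_{\Delta'}w(\Delta\times\Delta')\,\Delta'
\]
in $B_\Delta$. By~\eqref{eq:cyc}, the coefficient of an edge $e$ in $\partial Y_\Delta$ equals, up to sign, that of $\Delta$ in $\gamma_e$. If it is not zero, then the cycle $\gamma_e$ has another $2$-cell adjacent to $\Delta$. When $B_\Delta$ is a triangle or a tetrahedron, this shows the following.
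\begin{itemize}
\item[($*$)] For each edge $e$ of $\partial Y_\Delta$, some parallelogram has one edge of direction $e$ in $e\times\Delta$ and the other outside $\Delta\times B_\Delta$.
\end{itemize}

\smallskip
{\bf Step 1: we can make $Y_\Delta=0$ whenever $B_\Delta$ is a tetrahedron.} Let $B_\Delta=T=\{b_0,\dots,b_3\}$ and $Y_\Delta\ne0$. Put
\[
A=\Delta\times T,\qquad E_l=\Delta\times(T\setminus b_l),\qquad L=D\setminus A .
\]
By Lemma~\ref{lem:side}(1), $L$ lies in one coset of $\sz A$. If $E_l$ is a cell, then $L$ has at most two parts with respect to $E_l$, and each is connected by horizontal edges. An edge of $L$ parallel to an edge of $T$ at $b_l$ would join these parts, and $D$ would be scalable by Lemma~\ref{lem:layers}. So $L$ has no such edge.

If $Y_\Delta$ has at least two triangles and $\partial Y_\Delta\ne0$, then some edge of $\partial Y_\Delta$ is missing from one of these triangles. This contradicts ($*$).

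Let $Y_\Delta$ have a single triangle $\Delta'$, and let $E=\Delta\times\Delta'$. By ($*$), one of the two parts of $L$ is joined to $E$ by parallelograms in two directions of $\Delta'$. By Lemma~\ref{lem:star}(2), this part contains a translate of $\Delta'$. By Lemma~\ref{lem:side}(2), its coset is used by at most one side of the polygon dual to $E$. One side together with two parallel sides cannot bound a polygon, so the coset of $A\setminus E$ is used too. Hence $A$ is a cell, and so are all $E_l$. This again contradicts ($*$).

Thus $Y_\Delta$ is a multiple of $\partial T$, all $E_l$ are cells, and $L$ has no direction of $T$. So $L$ consists of two layers $M\ni h$ and $M'\ni h'$, each connected by edges parallel to those of $\Delta$. They are the parts of $L$ with respect to every $E_l$. Therefore $h+h'\in x_T+\sz\Delta$.

We claim that $A$ is a cell. Otherwise, by Lemma~\ref{lem:side}(2), the polygon dual to $E_l$ has two pairs of parallel sides. Its sides $H,H'$ at $v$ have the cells $E_l\cup M$ and $E_l\cup M'$. Let $g$ be new on the side opposite to $H$. Lemma~\ref{lem:new}(3), applied to $h$ and $g$, gives $\frac{h+g}2\in\aff E_l$. Lemma~\ref{lem:new}(4) gives $h+g\notin\sz\Delta$, since $M$ has no direction of $T$.

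Consequently $g+h'\equiv p+a$ for some $p\in\Delta+b_l$ and $a\in E_l$, and $[p,a]$ is a box in $A$. Apply Lemma~\ref{lem:new}(3) to the segment $H'$ and the points $p,g$, which are new at its ends. It gives $h'+\tau\in\Delta+b_l$ and $g+\tau\in E_l$. So the point
\[
\frac{h+h'}2=\frac{h+g}2+\frac{h'-g}2
\]
lies in $\aff A$, and its barycentric coordinate at $b_l$ is $\frac12$. This cannot hold for all four $l$, and the claim follows.

Adding a constant to $s_A$ on the directions of $\Delta$ now makes $Y_\Delta=0$. It changes $w$ only on the four walls $E_l$. For their second factors $\Delta'$ we have $B_{\Delta'}=\Delta$, so the other chains considered in this step are not affected.

\smallskip
{\bf Step 2: now $w=0$.} Let $w(E)\ne0$ for $E=\Delta\times\Delta'$. By Step~1 and Lemma~\ref{lem:tri}, $B_\Delta=\Delta'$ and $B_{\Delta'}=\Delta$. By ($*$), parallelograms join $E$ to other parts of $D$ in all three directions of $\Delta'$. By Lemma~\ref{lem:star}(2), a part serving two of these directions would contain a translate of $\Delta'$, contrary to $B_{\Delta'}=\Delta$. So each of the three other parts has a direction of $\Delta'$, and likewise a direction of $\Delta$. A $5$-cell between $E$ and $D$ contains one of these parts, by (D2). It therefore violates (B$'$).

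\smallskip
{\bf Step 3: all $\gamma_e$ vanish.} Since $w=0$, the cycle $\gamma_e$ consists of parallelograms. Suppose that it contains $\Pi$. Then $\Pi$ lies in a $3$-cell $A\subset B=B_e$ such that $e\times A$ is a cell. As no $4$-cell is a box, $A$ is a pyramid or a prism. Each edge of $\Pi$ that lies in a triangle of $A$ lies in a second parallelogram of $\gamma_e$. So its direction occurs in $L=B\setminus A$.

We now work with classes modulo $e$. The set $L$ lies in the three cosets of $\sz A$ not containing $A$. If $A$ is a prism, then the sum of $A$ and an edge with a direction of its triangle fills a coset. If $A$ is a pyramid, the same holds for the sum of $A$ and two edges with the directions of $\Pi$. If these two edges lie in one coset, then the sum of $A$ and their union already fills it. Indeed, they either lie in different cosets of $\sz\Pi$, or meet and span a translate of $\Pi$ in $L$, which we include in the union.

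Suppose that $L$ lies in one coset. Then $(e\times B)^{(2)}$ contains a hyperplane, so $\dim B=5$ by (B$'$). Hence $L$ contains points $g,g'$ that are new on non-parallel facets of the face dual to $A$. Then $g+g'\notin A^{(2)}$ by Lemma~\ref{lem:new}(2). Also $g+g'\notin e+A^{(2)}$, since $B$ has no edge of direction $e$. This is a contradiction.

So $L$ meets at least two cosets, and $B^{(3)}+\{0,e\}$ is everything. For any $p\in D$ there is then a point $a\in e\times B$ such that $[p,a]$ is a translate of a subcell of $B$. Thus $n_e(p)=n_e(a)$. It follows that $D=e\times B$, which is scalable.

Hence all $\gamma_e$ vanish, and $D$ is scalable by Lemma~\ref{lem:glue}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Let $E=\Delta\times\Delta'$ be a cell, dual to a polygon $G$. Call a side of $G$ {\it split} if its cell has the form $\Delta\times T$ or $T\times\Delta'$.

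\begin{lemma}\label{lem:split}
The polygon $G$ has at most two split sides. If it has two, they are adjacent and of different forms.
\end{lemma}

\begin{proof}
Let $R,R^*$ be split sides, with new points $r,r^*$, and let $D(R)=\Delta\times T$. By Lemma~\ref{lem:side}(2), the cosets of $r$ and $r^*$ are distinct and are used by no other side. So either $G$ has three sides, or it has two further sides, which are parallel and use the third coset.

In the second case, let $h$ be new on either of these two sides. It lies in a common $6$-cell with $D(R)$. We show that all such $h$ lie in one row, which contradicts Lemma~\ref{lem:new}(4).

Let $D(R^*)=\Delta\times T^*$. Then $D(R^*)^{(2)}$ contains three rows of the coset of $h+r$. If $h+r$ were in one of them, then $[h,r]$ would be a translate of a box of $D(R^*)$. So $h$ would lie in $\Delta\times B_\Delta$, contrary to Lemma~\ref{lem:tri}. Thus $h+r$ lies in the fourth row.

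Let $D(R^*)=T^*\times\Delta'$. Then $D(R^*)^{(2)}$ contains three columns of that coset. So $[h,p]$ is a translate of a box of $D(R^*)$ for some $p\in\Delta+r$. By (D2), $p$ lies on no edge with a direction of $\Delta'$. Hence this box is an edge of $T^*$ at $r^*$, and the row of $h$ is again determined.

So $G$ has three sides. Adjacent split sides have different forms by Lemma~\ref{lem:tri}, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume (A) and (B). All cells are scalable by Propositions~\ref{prop:4}, \ref{prop:5} and~\ref{prop:6}. So Section~\ref{sec:glue} applies to the complex of all cells.

By (B$'$), a wall with several factors is $e\times F$ with a single $4$-dimensional factor $F$, or $e\times e'\times T$, or $\Delta\times T$. Suppose that $w=0$. A $4$-cell $e\times F'$ is not a box, so $F'$ contains a triangle. Apply~\eqref{eq:cyc} to $e$ and to a direction of this triangle, and subtract. We get $\gamma_e=0$. Then $P$ has a scaling by Lemma~\ref{lem:glue}, so it is affinely Voronoi. It remains to achieve $w=0$.

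Let $w(A)\ne0$ for $A=\Delta\times T$. For each of the four triangles $\Delta'\subset T$, relation~\eqref{eq:cyc} gives a second split side of the polygon dual to $\Delta\times\Delta'$. By Lemma~\ref{lem:split}, its cell is $(\Delta\cup\{r\})\times\Delta'$ for some $r$, and it lies in one of the two chambers containing $A$. So one such chamber $D$ contains two of these cells.

Write $T=\{0,y_0,y,y'\}$. Let the two cells correspond to the triangles $\{0,y_0,y\}$ and $\{0,y_0,y'\}$, with the points $r$ and $r'$. Both points lie outside the hyperplane $\sz A$, so
\[
r+r'\equiv a+\alpha y_0+\beta y+\beta'y',\qquad a\in\sz\Delta,\quad \alpha,\beta,\beta'\in\{0,1\}.
\]
Choose the origin in $\Delta$ so that $a\in\Delta$. Apply Lemma~\ref{lem:star}(1) to the cell $[0,r+\beta y]$ and the points $r'+\beta'y'$ and $a+\alpha y_0$. It gives $r=r'$. Hence $D\supset T^*\times T$, where $T^*=\Delta\cup\{r\}$.

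In fact $D=T^*\times T$. Indeed, a point $p\in D\setminus A$ lies outside $\sz A$, so $p+r+b\in A^{(2)}$ for some $b\in T$. Then $[p,r+b]$ is a translate of a box of $A$. The point $r+b$ lies on no edge with a direction of $\Delta$, so $p\in r+T$.

Consider a subcell of $D$ that is a product of two triangles. By Lemma~\ref{lem:split}, the two walls of $D$ through it give all the split sides of its polygon. So~\eqref{eq:cyc} shows that the difference between the values of $\kappa$ on $T^*$ and on $T$, measured from $D$, is the same on all eight walls of $D$. Adding a constant to $s_D$ on the directions of $T^*$ makes $w$ vanish on these walls.

No wall lies in two chambers of this form, since that would give three split sides. So we can make this change in all such chambers at once, and it is $\Gamma$-invariant. We obtain $w=0$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:seven}]
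Combine Theorem~\ref{thm:main} with Proposition~\ref{prop:free}.
\end{proof}

\section{Concluding remarks}\label{sec:end}

Our argument does not prove the Voronoi conjecture for any $d\ge7$. The main use of the dimension is that a $4$-dimensional space of classes has only four cosets when $d=6$. The proof does suggest dividing the general case into a local question and a global one.

\begin{problem}
Is every dual cell of every parallelohedron scalable?
\end{problem}

\begin{problem}
Is a parallelohedron affinely Voronoi whenever all its dual cells are scalable?
\end{problem}

We do not know the answers even for combinatorially Voronoi parallelohedra of dimension $7$.

\end{document}
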